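\documentclass[10pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\JJ}{\mathcal{J}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\pr}{\mathrm{pr}}
\title{Lagrangian embeddings over a negatively curved base}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that a closed Lagrangian submanifold of $\C^n$ which fibres, up to homotopy, over a negatively curved manifold of dimension at least three bounds a disk of positive area with boundary in a fibre. This combines the non-embedding theorems of Gromov and of Viterbo and Eliashberg, as asked for by Cieliebak and Mohnke. No monotonicity, orientability or spin assumption is needed. Applications include the non-existence of Lagrangian embeddings for products of a positively curved manifold with such a base, restrictions on the higher homotopy groups of Lagrangian submanifolds of $\C^n$ and $\CP^n$, and a criterion for non-displaceability. The proof rests on a stretching along the fibres which confines the boundaries of holomorphic disks.
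\end{abstract}

\section{Introduction}

There are two classical reasons for a closed manifold to have no Lagrangian embedding into $\C^n$. Gromov's holomorphic disks~\cite{Gr} exclude manifolds with vanishing first Betti number. The arguments of Viterbo and Eliashberg~\cite{Vi,EGH} exclude negatively curved manifolds of dimension at least three. At the end of the introduction to~\cite{CM}, Cieliebak and Mohnke asked whether the two methods can be combined, and proposed the product of a positively and a negatively curved manifold as a test case. In this paper we give such a combination.

The manifolds $L$, $N$, $P$ and $V$ below are connected. We say that a closed manifold $N$ of dimension $k\geq 3$ has {\em low rank} if it carries a metric of nonpositive sectional curvature for which the parallel Jacobi fields along each closed geodesic form a space of dimension at most $k-2$. The main examples are the manifolds of negative curvature of dimension at least three. Further examples are their products, and locally symmetric spaces of noncompact type without a local factor $\mathbb H^2$.

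We say that a map $f:L\to N$ is of {\em finite type} if its homotopy fibre is dominated by a finite complex. Since $N$ is aspherical, the homotopy fibre is the pullback to $L$ of the universal cover of $N$. A smooth fibre bundle with closed total space is of finite type, and so is any map homotopy equivalent to one. Let $D$ be the closed unit disk. If $L$ is a submanifold of $X$, we call a smooth map $w:(D,\p D)\to(X,L)$ a {\em vertical disk} if the loop $f\circ w|_{\p D}$ is contractible. For a fibre bundle, this means that the boundary of $w$ can be deformed into a fibre.
\medskip

{\bf Linear and projective space. }
Let $B^2(r)\subset\C$ be the open disk of radius $r$. Let $V$ be a geometrically bounded symplectic manifold (see~\cite{ALP,Si}), for example a product of closed symplectic manifolds, copies of $\C$, and cotangent bundles of closed manifolds. We give a line in $\CP^n$ the area $\pi$. Our main results are the following.

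\begin{thm}\label{thm:main}
Let $L\subset V\times B^2(r)$ be a closed Lagrangian submanifold, and $f:L\to N$ a map of finite type to a manifold of low rank. Then $L$ bounds a vertical disk $w$ with
$$
   0<\int_Dw^*\om<\pi r^2.
$$
In particular, for $L\subset\C^n$ the Liouville class does not vanish on the kernel of $f_*:\pi_1(L)\to\pi_1(N)$.
\end{thm}

\begin{thm}\label{thm:proj}
Let $L\subset\CP^n$ be a closed Lagrangian submanifold, and $f:L\to N$ a map of finite type to a manifold of low rank. Then $L$ bounds a vertical disk whose area lies in $(0,\pi/2]$.
\end{thm}

If $N$ is replaced by a point, Theorem~\ref{thm:main} for $\C^n$ becomes Gromov's theorem, with the area bound of Sikorav~\cite{Si2}. If $L=N$, vertical disks in $\C^n$ have area zero, and we recover the theorem of Viterbo and Eliashberg for $\C^n$. Aspherical spin Lagrangians were treated by Fukaya~\cite{Fu} and Irie~\cite{Ir} using virtual techniques. Their theorem was recently generalized by Li~\cite{Li}, with applications to connected sums. For {\em monotone} Lagrangians, Damian~\cite{Da1,Da2} obtained restrictions from the homology of the universal cover; they apply, for instance, to products of aspherical manifolds with even-dimensional spheres. In our results the fibre is arbitrary, and nothing is assumed about the Maslov class.
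\medskip

{\bf Positive times negative curvature. }
The first application settles the test case of~\cite{CM} in $\C^n$ whenever the negatively curved factor has dimension at least three.

\begin{cor}\label{cor:product}
Let $N$ have low rank, and let the closed $n$-manifold $L$ be homotopy equivalent to a fibre bundle over $N$ with closed fibre $P$.

(a) If $H_1(P;\Q)=0$, e.g.\ if $P$ has positive Ricci curvature, then $L$ has no Lagrangian embedding into $\C^n$.

(b) If $H_1(P;\Z)=0$, then $L$ has no Lagrangian embedding into $\CP^n$.
\end{cor}

\begin{proof}
The boundary class of a vertical disk comes from $H_1(P;\Z)$. In case (a) it is torsion, so the area is zero. In case (b) it vanishes, so the area lies in $\pi\Z$.
\end{proof}

Both hypotheses in (a) matter. By~\cite{ALP}, the product of an embedded and an immersed closed Lagrangian in linear spaces has a Lagrangian embedding. This gives the following examples.

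(1) Let $N$ be a closed orientable hyperbolic $3$-manifold. It is parallelizable, so it has a Lagrangian immersion into $\C^3$. Hence, for $m\geq1$, the product $S^m\times N$ has a Lagrangian embedding into $\C^{m+3}$ if and only if $m=1$.

(2) Let $\Sigma\subset\C^2$ be one of Givental's nonorientable Lagrangian surfaces of negative Euler characteristic (see~\cite{ALP}). Then $S^m\times\Sigma$ embeds for all $m$. So the corollary fails for negatively curved bases of dimension two.
\medskip

{\bf Higher homotopy groups. }
The next application involves no fibration in its statement.

\begin{cor}
Let $L$ be a closed Lagrangian submanifold of $\C^n$ or $\CP^n$ whose fundamental group is that of a manifold of low rank. Then, for some $j\geq2$, the abelian group $\pi_j(L)$ is not finitely generated.
\end{cor}

\begin{proof}
Otherwise, by Serre's theorem, the universal cover of $L$ has finitely generated total homology. Being simply connected, it is then homotopy equivalent to a finite complex. So the classifying map $L\to N$ is of finite type. Vertical disks have contractible boundary in $L$, hence area zero in $\C^n$ and area in $\pi\Z$ in $\CP^n$. This contradicts Theorems~\ref{thm:main} and~\ref{thm:proj}.
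\end{proof}

{\bf Displaceability. }
A closed Lagrangian on which all disks have area zero cannot be displaced by a Hamiltonian isotopy~\cite{Gr}. Over a base of low rank, it suffices to check the vertical disks.

\begin{thm}\label{thm:disp}
Let $L\subset V$ be a closed Lagrangian submanifold with a map of finite type to a manifold of low rank. If all vertical disks have area zero, then $\phi(L)\cap L\neq\emptyset$ for every compactly supported Hamiltonian diffeomorphism $\phi$.
\end{thm}

{\bf Confinement. }
All these results follow from a statement about a neighbourhood of $L$, which holds in any symplectic manifold.

\begin{thm}\label{thm:conf}
Let $L\subset(X,\om)$ be a closed Lagrangian submanifold, and $f:L\to N$ a smooth fibre bundle over a manifold of low rank. Fix a Riemannian distance on $N$ and numbers $E,\rho>0$. Then there exist a point $x\in N$, a relatively compact open neighbourhood $U$ of $L$, and an $\om$-tame almost complex structure $J_U$ near $\bar U$ with the following property.

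Let $u:(D,\p D)\to(X,L)$ be a smooth map whose restriction to $u^{-1}(U)$ is $J_U$-holomorphic of area at most $E$. If the loop $f\circ u|_{\p D}$ passes through $x$, then it lies in the ball $B_\rho(x)$.
\end{thm}

Stretching the neck around $L$ does not give this directly, because closed geodesics in the fibres can have arbitrarily large index. Instead, we make the projection $T^*L\to T^*N$ holomorphic on $U$. A disk may leave $U$ in the fibre direction, so its projection has holes. We stretch along the fibres until these holes shrink to points, and fill them in. The dimension count of Viterbo and Eliashberg can then be carried out in $T^*N$, where the fibres play no role. Multiple covers cause no difficulty, and no virtual techniques are used.

\begin{remark}
We do not treat orientable surfaces as bases. In particular, we do not decide whether $S^m\times\Sigma_g$ embeds into $\C^{m+2}$ for $m,g\geq2$. Nor do we obtain fibrewise versions of the bound $\pi/(n+1)$ or of the Maslov index bounds in~\cite{CM}.
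\end{remark}

\section{Planar curves in cotangent bundles}\label{sec:base}

In this section we work on the base $N$. The goal is Proposition~\ref{prop:base}, a version of the Viterbo--Eliashberg argument for curves which are only defined near the zero section.
\medskip

{\bf Closed geodesics. }
Low rank enters only through asphericity and the following variant of~\cite[Lemma 2.2]{CM}.

\begin{lemma}\label{lem:metric}
Let $g_0$ be a metric on $N^k$ as in the definition of low rank, and $c>0$. There are metrics $g$ arbitrarily close to $g_0$ whose closed geodesics of length at most $c$ are all nondegenerate of Morse index at most $k-3$.
\end{lemma}

\begin{proof}
In nonpositive curvature, closed geodesics have index zero and periodic Jacobi fields are parallel. Discarding the tangent field, we see that index plus nullity is at most $k-3$ for every closed $g_0$-geodesic. This sum is upper semicontinuous. Moreover, closed geodesics of length at most $c$ for metrics converging smoothly to $g_0$ subconverge to closed $g_0$-geodesics. So the bound persists, up to length $c$, for $g$ near $g_0$. By the bumpy metric theorem we may choose $g$ with nondegenerate closed geodesics.
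\end{proof}

{\bf Planar curves. }
Let $W$ be a symplectic manifold with a compatible almost complex structure $J$ and the associated metric. A {\em planar curve in $W$} is a proper $J$-holomorphic map $v:S\to W$, where $S$ is a possibly disconnected Riemann surface without boundary, all components of $S$ have genus zero, and $v$ is nonconstant on each of them.

We use two standard local facts (see~\cite{Si,MS}). The first is the {\em monotonicity lemma}: a nonconstant holomorphic curve which passes through the centre of a small ball, and is proper in that ball, has area at least a constant times the squared radius. The second is that continuous $W^{1,2}_{\rm loc}$ solutions of the Cauchy--Riemann equation are smooth. We also need the following form of the compactness theorems in~\cite{Fi} and~\cite[Theorem 1]{FH}.

\begin{thm}[Fish, Fish--Hofer]\label{thm:FH}
Let $W_1\subset W_2\subset\cdots$ be open sets exhausting $W$. Let $v_j$ be planar curves in $W_j$ whose areas over each compact subset of $W$ are bounded as $j\to\infty$. Then, after passing to a subsequence, there is a planar curve $v$ in $W$ such that

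(a) the image of $v$ contains every limit in $W$ of points $x_j\in{\rm im}\,v_j$;

(b) the area of $v$ over any open set is at most the upper limit of the areas of the $v_j$ over that set.
\end{thm}

The cited theorems give a nodal limit of genus zero, from which we have deleted the constant components. This does not affect (a), since by monotonicity the limit has positive area in every ball around a limit point.

\begin{lemma}\label{lem:remove}
Let $Z\subset W$ be finite. A planar curve of finite area in $W\setminus Z$ extends to a planar curve in $W$ of the same area.
\end{lemma}

\begin{proof}
By induction we may assume $Z=\{z\}$. Pick a small closed coordinate ball $B$ centred at $z=0$ whose boundary is transverse to the curve $v$. Let $S_0$ be a component of the domain. By Koebe's theorem we may view $S_0$ as an open subset of the Riemann sphere. The finitely many circles in $S_0\cap v^{-1}(\p B)$ cut the sphere into open regions $R$. Each $R\cap S_0$ is connected, since a path in $S_0$ leaving $R$ must return through the same circle. So $R\cap S_0$ is mapped either into $B$ or into its complement.

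In the first case, extend $v$ by $0$ to $R\setminus S_0$. By properness the extension is continuous. For each coordinate $v^i$ and $\delta>0$, the functions $\max(\pm v^i-\delta,0)$ are locally Lipschitz on $R$, with Dirichlet energy bounded independently of $\delta$. Letting $\delta\to0$, we find that $v\in W^{1,2}_{\rm loc}(R)$, with $dv=0$ almost everywhere on $R\setminus S_0$. Thus $v$ is smooth and holomorphic on $R$.

The ball $B$ contains no nonconstant holomorphic sphere, so every component which meets $B$ also meets $\p B$. There are only finitely many such components. Hence the preimage of $B$ under the extended map is compact, and the extension is proper.
\end{proof}

{\bf Curves in $T^*N$. }
Fix $c>0$ and a metric $g$ as in Lemma~\ref{lem:metric}. Let $\lambda_N=p\,dq$ and $\om_N=d\lambda_N$. Away from the zero section we write $\lambda_N=e^s\alpha$, where $s=\log|p|$ and $\alpha$ is the contact form on the unit cotangent bundle. Let $\sigma(q,p):=(q,-p)$.

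Denote by $\JJ$ the space of compatible almost complex structures on $T^*N$ with $\sigma^*J=-J$ which are cylindrical on $\{s\geq0\}$. The latter means that $J$ is invariant under translation in $s$, preserves $\ker\alpha$, and maps $\p_s$ to the Reeb field. The Sasaki metric provides such a structure on $\{s\geq0\}$, and polar decomposition with respect to a $\sigma$-invariant metric extends it. So $\JJ\neq\emptyset$.

For a planar curve $v$ and a regular value $b\geq0$ of $s\circ v$, Stokes' theorem gives
\begin{equation}\label{eq:flux}
   \Phi(b):=\int_{\{s\circ v=b\}}v^*\alpha
   =e^{-b}\int_{\{|p|\circ v<e^b\}}v^*\om_N.
\end{equation}
The function $\Phi$ is nondecreasing, because $v^*d\alpha\geq0$ over $\{s\geq0\}$.

\begin{lemma}\label{lem:punctured}
Let $J\in\JJ$. Let $v:S\to T^*N$ be a connected planar curve whose area over $\{|p|<R\}$ is at most $cR$ for all $R\geq1$. Then $S$ is a sphere with finitely many punctures, at which $v$ is asymptotic to closed geodesics of total length at most $c$.
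\end{lemma}

\begin{proof}
We have $\Phi\leq c$. Let $Y$ be a component of $\{s\circ v>b_0\}$, where $b_0>0$ is a regular value, and let $\Phi_Y\geq0$ be its contribution to $\Phi$. Since $s\circ v$ is subharmonic on $Y$, it is unbounded there. In the translation invariant metric, the area of the part of $Y$ between regular levels $b_1<b_2$ equals
$$
   \int_{b_1}^{b_2}\Phi_Y(b)\,db+\Phi_Y(b_2)-\Phi_Y(b_1)
   \leq(b_2-b_1+1)\,\Phi_Y(b_2).
$$
Take $b_1$ large and $2\leq b_2-b_1\leq3$. Monotonicity then bounds $\lim_{b\to\infty}\Phi_Y(b)$ from below by a positive constant depending only on $J$. So the number of components $Y$ is bounded independently of $b_0$, and $S$ has finitely many ends.

Consider the cutoff function which is $1$ for $s\leq0$, equals $1-s/T$ for $0\leq s\leq T$, and vanishes for $s\geq T$. Its pullback to $S$ has Dirichlet energy $T^{-2}\int_0^T\Phi\leq c/T$. Hence $S$ is parabolic. A parabolic planar surface with finitely many ends is a punctured sphere. The bound $\Phi\leq c$ shows that $v$ has finite Hofer energy. The assertion now follows from the asymptotics of finite energy curves (see~\cite{We}).
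\end{proof}

{\bf Real disks. }
A holomorphic map from a punctured disk to $T^*N$ with boundary on $N$ extends to the doubled domain by $v(1/\bar z):=\sigma(v(z))$. We call it a {\em real disk} if it is asymptotic at its interior punctures to closed geodesics of length at most $c$, and its double is a simple curve.

\begin{lemma}\label{lem:generic}
There exist $J\in\JJ$ and $x\in N$ such that $x$ lies on the boundary of no real disk.
\end{lemma}

\begin{proof}
Let $v$ be a real disk. Injective points of its double are dense, so there is one, say $z$, in the interior of $D$ with $0<|p(v(z))|<1$. Then $\sigma(v(z))$ does not lie in the image of the disk, which is closed. Thus any perturbation of $J$ supported near $v(z)$ can be made $\sigma$-anti-invariant without changing it along $v$. The usual transversality argument therefore works within $\JJ$; see~\cite[Appendix A]{MO} for punctured curves with boundary.

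So for generic $J\in\JJ$, the real disks asymptotic to geodesics $\gamma_1,\dots,\gamma_m$ form a manifold of dimension
$$
   (k-3)(1-m)+\sum_{i=1}^m\ind(\gamma_i)\leq k-3.
$$
This is half the index $(k-3)(2-2m)+2\sum\ind(\gamma_i)$ of the double; see~\cite[Sections 2 and 3]{CM} for the index in terms of Morse indices. After adding a boundary marked point, we have countably many manifolds of dimension at most $k-2$. Their images in $N^k$ have measure zero.
\end{proof}

By a {\em continuum} we mean a compact connected metric space with more than one point. Every nonempty open subset of a continuum is uncountable.

\begin{prop}\label{prop:base}
Let $x$ be as in Lemma~\ref{lem:generic} and $\rho>0$. There is a compatible almost complex structure $J_N$ on $T^*N$ with $\sigma^*J_N=-J_N$ and the following property. No planar curve in $\{|p|<1/2\}$ of area at most $c/2$ contains in its image a continuum $K\subset N$ with $x\in K$ and ${\rm diam}\,K\geq\rho$.
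\end{prop}

\begin{proof}
Let $J$ be as in Lemma~\ref{lem:generic}. We claim that, for some integer $j$, the pullback of $J$ under $(q,p)\mapsto(q,jp)$ has the required property.

If not, we obtain $J$-holomorphic planar curves $v_j$ in $\{|p|<j/2\}$ of area at most $jc/2$, containing continua $K_j$ as in the statement. Since $\Phi$ is nondecreasing, letting $e^b\to j/2$ in~\eqref{eq:flux} shows that $\Phi\leq c$. So the area of $v_j$ over $\{|p|<R\}$ is at most $cR$ for $1\leq R<j/2$. Pass to a subsequence for which Theorem~\ref{thm:FH} applies and $K_j\to K$ in the Hausdorff metric. Then $K\subset N$ is a continuum containing $x$, and it lies in the image of the limit curve. By properness and Lemma~\ref{lem:punctured}, it is covered by finitely many punctured spheres asymptotic to geodesics of length at most $c$. We replace these by the underlying simple curves.

Let $v$ be one of them. Recall that two simple curves with different images meet in a countable set, and that a simple curve has only countably many non-injective points (see~\cite{MS,We}). If the image of $v$ is not $\sigma$-invariant, then it meets $N$ in a countable set, since these points also lie on its mirror image. If the image is $\sigma$-invariant, then $\sigma\circ v=v\circ\tau$ for an antiholomorphic involution $\tau$ of the domain, and $v^{-1}(N)$ is the union of ${\rm Fix}(\tau)$ and a countable set. If ${\rm Fix}(\tau)$ is nonempty, it is a circle, which avoids the punctures because $v$ is proper. So it bounds a real disk.

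Thus all but countably many points of $K$ lie on the boundaries of finitely many real disks. The union of these boundaries is closed, so it contains all of $K$. This contradicts the choice of $x$.
\end{proof}

\section{Stretching along the fibres}\label{sec:stretch}

In this section we prove Theorem~\ref{thm:conf}.
\medskip

{\bf The projection to $T^*N$. }
Choose a complement $H$ of $\ker df$ in $TL$. A covector at $y\in L$ can be written uniquely as $\xi+f^*p$, where $\xi$ vanishes on $H$ and $p\in T^*_{f(y)}N$. Define
$$
   \Pi:T^*L\to T^*N,\qquad(y,\xi+f^*p)\mapsto(f(y),p),
$$
and set $a:=|\xi|$ with respect to some Riemannian metric on $L$. The canonical $1$-form of $T^*L$ is $\theta+\Pi^*\lambda_N$, where $\theta=\xi\,dy$. Hence
$$
   \om=d\theta+\Pi^*\om_N.
$$
The fibres of $\Pi$ are the cotangent bundles of the fibres of $f$, with their canonical symplectic forms. So $\VV:=\ker d\Pi$ is a symplectic subbundle. Let $\HH$ be its $\om$-orthogonal complement, which is also its $d\theta$-orthogonal complement. We write $\tilde\zeta\in\HH$ for the lift of a tangent vector $\zeta$ of $T^*N$.

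Identify a neighbourhood of $L$ in $X$ with a neighbourhood of the zero section in $T^*L$. Rescale $g_0$ so that this neighbourhood contains $\{a=0,\ |p|_{g_0}\leq2\}$. Put $c:=8E$. Choose $g$ as in Lemma~\ref{lem:metric}, so close to $g_0$ that the neighbourhood contains $\{a=0,\ |p|\leq1\}$, where $|p|=|p|_g$. Let $x$ and $J_N$ be given by Proposition~\ref{prop:base}. From now on, lengths in $T^*N$ are measured with $\om_N(\cdot,J_N\cdot)$.

The scaling $\xi\mapsto t\xi$ multiplies $\theta$ by $t$ and preserves $\Pi$, so it preserves $\HH$. Therefore $d\theta(\tilde\zeta_1,\tilde\zeta_2)$ is homogeneous of degree one in $\xi$, and $d\log a(\tilde\zeta)$ is homogeneous of degree zero. By compactness there is a constant $C$ such that, over $\{|p|\leq1\}$,
\begin{equation}\label{eq:homog}
   |d\theta(\tilde\zeta_1,\tilde\zeta_2)|\leq Ca\,|\zeta_1||\zeta_2|,
   \qquad|d\log a(\tilde\zeta)|\leq C|\zeta|.
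\end{equation}
Fix $\eps>0$ with $C\eps\leq1/2$, so small that the closure of
$$
   U:=\{a<\eps,\ |p|<1\}
$$
lies in our neighbourhood of $L$.
\medskip

{\bf Almost complex structures. }
On $\{a>0\}$, let $e_1\in\VV$ be the generator of the scaling, and define $e_2\in\VV$ by $\om(\cdot,e_2)=d\log a$ on $\VV$. Then $\om(e_1,e_2)=1$. Choose a compatible complex structure $I$ on $\VV|_{\{a>0\}}$ with $Ie_1=e_2$. In the associated metric $|e_2|=1$, so $d\log a|_\VV$ has norm $1$.

For each integer $j\geq1$, choose a compatible complex structure $I_j$ on all of $\VV$ which equals $I$ on $\{a\geq e^{-j}\eps/2\}$. Let $J_j$ be the direct sum of $I_j$ and the lift of $J_N$ to $\HH$. Then $\Pi$ is $(J_j,J_N)$-holomorphic, and $J_j$ is independent of $j$ on $\{a\geq\eps/2\}$. For a tangent vector $\eta=\eta'+\tilde\zeta$ at a point of $\bar U$, with $\eta'\in\VV$, the first estimate in~\eqref{eq:homog} gives
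$$
   \|\eta\|^2:=\om(\eta,J_j\eta)\geq|\eta'|^2+\tfrac12|\zeta|^2.
$$
So $J_j$ is tame near $\bar U$. Moreover, with a constant $C'$ independent of $j$,
\begin{equation}\label{eq:est}
   |d\Pi(\eta)|\leq\sqrt2\,\|\eta\|\ \text{ on }\bar U,\qquad
   |d\log a(\eta)|\leq C'\|\eta\|\ \text{ on }\bar U\cap\{a\geq e^{-j}\eps/2\}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
We show that $J_U=J_j$ works for some $j$. Suppose not, and let $u_j$ be a counterexample for $J_j$. Set
$$
   \Om_j:=u_j^{-1}(U),\qquad v_j:=\Pi\circ u_j:\Om_j\to T^*N.
$$
The map $v_j$ is $J_N$-holomorphic, and by~\eqref{eq:est} it has area at most $2E$. The continuum $K_j:=v_j(\p D)\subset N$ contains $x$ and has diameter at least $\rho$. We regard $a$ and $|p|$ as functions on $\Om_j$.
\smallskip

{\em Step 1: a short level set.}
Let $T_j:=\{e^{-j}\eps/2<a<\eps/2\}\subset\Om_j$. In standard coordinates on $D$ the area density of $u_j$ is $\|\p_1u_j\|^2$, and $v_j$ is conformal. The coarea formula and~\eqref{eq:est} yield
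$$
   \int_{\log(\eps/2)-j}^{\log(\eps/2)}
   {\rm length}\bigl(v_j|_{\{\log a=t\}}\bigr)\,dt
   =\int_{T_j}|\nabla\log a|\,|\p_1v_j|\leq\sqrt2\,C'E.
$$
So $a$ has a regular value $b_j\in(0,\eps/2)$ such that the restriction of $v_j$ to $\Gamma_j:=\{a=b_j\}$ has total length at most $2C'E/j$.

The set $\Gamma_j\cap\{|p|\leq3/4\}$ is compact, so every noncompact component of $\Gamma_j$ contains points with $|p|>3/4$. For large $j$, the length bound therefore implies that every component of $\Gamma_j$ which meets $\{|p|\leq1/2\}$ is a circle.
\smallskip

{\em Step 2: the number of holes is bounded.}
Call a component $Y$ of $\{a>b_j\}\subset\Om_j$ {\em large} if it contains a point $z$ with $a=3\eps/4$ and $|p|\leq1/2$. A ball of fixed radius around $u_j(z)$ lies in $\{\eps/2<a<\eps,\ |p|<1\}$, where $J_j$ does not depend on $j$. By monotonicity, $u_j|_Y$ has area at least some $\hbar>0$ independent of $j$. So there are at most $E/\hbar$ large components.

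Remove their closures from $\Om_j\cap\{|p|<1/2\}$, and let $S_j$ be the component of the remaining open subset of $D$ which contains $\p D$. The function $a$ vanishes on $\p D$ and omits the value $3\eps/4$ on $S_j$. Hence $a<3\eps/4$ on $S_j$, and the closure of $S_j$ in $D$ lies in $\Om_j$.

Let $z\in\bar S_j\setminus S_j$ be a point with $|p|<1/2$. Then $z$ lies on the boundary of a large component $Y$. By Step~1 it lies on a circle $\ell\subset\Gamma_j$. One side of a collar of $\ell$ is contained in $Y$, so $S_j$ is disjoint from $\ell$. Being connected and containing $\p D$, the set $S_j$ lies outside $\ell$. As it accumulates at $z$ and misses $Y$, the component $Y$ lies inside $\ell$. A connected open set cannot lie inside two disjoint circles which are both contained in its closure. So each large component gives at most one such circle.

We conclude that $\bar S_j\setminus S_j$ is contained in the union of $\{|p|=1/2\}$ and at most $E/\hbar$ circles. The images of these circles under $v_j$ have length at most $2C'E/j$.
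\smallskip

{\em Step 3: filling the holes.}
After passing to a subsequence, the images of these circles, together with their mirror images under $\sigma$, converge to a finite (possibly empty) set $Z$. We may also assume that $K_j$ converges to a continuum $K\subset N$. It contains $x$ and has diameter at least $\rho$.

Reflect $v_j|_{S_j}$ across $\p D$ using $\sigma$. This gives a nonconstant $J_N$-holomorphic map of area at most $4E$ on a connected open subset of the Riemann sphere. By Step~2, there are numbers $\delta_j\searrow0$ such that this map is proper over
$$
   W_j:=\{|p|<1/2\}\setminus\{{\rm dist}(\cdot,Z)\leq\delta_j\}.
$$
Theorem~\ref{thm:FH} yields a planar curve in $\{|p|<1/2\}\setminus Z$, of area at most $4E$, whose image contains $K\setminus Z$. By Lemma~\ref{lem:remove} it extends to a planar curve in $\{|p|<1/2\}$. The image of the extension is closed in this set, so it contains $K$. Since $4E=c/2$, this contradicts Proposition~\ref{prop:base}.
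\end{proof}

\section{Proof for fibre bundles}\label{sec:bundles}

In this section we prove Theorem~\ref{thm:main} when $f$ is a smooth fibre bundle. The argument is a variant of Gromov's~\cite{Gr}. We replace his inhomogeneous term by a pole, so that the disks are holomorphic near $L$ and Theorem~\ref{thm:conf} applies to them.
\medskip

{\bf Setup. }
Pick $A<\pi r^2$ such that $L$ lies in the product of $V$ with a concentric open disk of area $A$. Compactify this disk by a point $\infty$ to a sphere $S^2$ of area $A$, and put
$$
   X:=V\times S^2,\qquad D_\infty:=V\times\{\infty\}.
$$
A sphere in $V$ of area in $(0,A]$ would give the required disk, with constant boundary. So we may assume that
\begin{equation}\label{eq:nospheres}
   \om(\pi_2(V))\cap[-A,A]=\{0\}.
\end{equation}
Apply Theorem~\ref{thm:conf} in $X\setminus D_\infty$, with $E=A$ and with $\rho$ smaller than the injectivity radius of $N$. We obtain $x$, $U$ and $J_U$. Pick $y\in f^{-1}(x)$.

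Identify $S^2$ with $\C\cup\{\infty\}$ so that $y=(y_V,0)$. After applying a Hamiltonian diffeomorphism supported near $y$ to all the data, we may assume that $L$ agrees near $y$ with $L_V\times\R$, where $L_V$ is a Lagrangian germ in $V$. Let $O\subset L$ be a small closed ball around $y$ in this product region. Pick $z_0\in\C$ such that $D_0:=V\times\{z_0\}$ is disjoint from $L$.

Let $J^0$ be the product of a geometrically bounded almost complex structure on $V$ and the standard structure on $S^2$. We consider families $J=(J_z)_{z\in D}$ of tame almost complex structures on $X$ which equal $J^0$ outside a fixed compact neighbourhood of $\bar U$ in $X\setminus D_\infty$. For $t\in(0,1)$, let $\MM(t,J)$ be the space of $J$-holomorphic maps $u:(D,\p D)\to(X,L)$ which represent the image of $[{\rm pt}\times S^2]$ in $H_2(X,L)$ and satisfy
$$
   u(0)\in D_\infty,\qquad u(t)\in D_0,\qquad u(1)=y.
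$$
These disks have area $A$, Maslov index $4$, and intersection number $1$ with $D_\infty$. The expected dimension of $\MM(t,J)$ is $(\dim L+4)-2-2-\dim L=0$.

Every such disk passes through the part of our compact neighbourhood outside $\bar U$. As $J$ may depend on $z$, perturbations in this region suffice for transversality (see~\cite{MS}). We can therefore fix a family $J^1$, with $J^1_z=J_U$ on $\bar U$ for all $z$, such that
$$
   \MM:=\{(t,u)\mid t\in(0,1),\ u\in\MM(t,J^1)\}
$$
is a transversely cut out $1$-manifold.
\medskip

{\bf Degenerations. }
Consider $u_\nu\in\MM(t_\nu,J_\nu)$, where $J_\nu$ converges smoothly. By Gromov compactness (see~\cite{Si,Fr,MS}), a subsequence converges to a principal disk together with disk and sphere bubbles, of total area $A$. The projection to $S^2$ is holomorphic near $D_\infty$. So all components have nonnegative intersection number with $D_\infty$, and these numbers add up to $1$.

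Suppose that a nonconstant component is a sphere, or a disk with boundary in $O$. Its area lies in $(0,A]$ and has the form $b+dA$, with $b\in\om(\pi_2(V))$ and $d\in\{0,1\}$. By~\eqref{eq:nospheres} the area equals $A$. Thus:
\begin{itemize}
\item[$(*)$] A nonconstant component which is a sphere, or a disk with boundary in $O$, is the only nonconstant component.
\end{itemize}

\begin{lemma}\label{lem:two}
Suppose that $t_\nu\to t>0$. Then either $t<1$ and a subsequence of $u_\nu$ converges smoothly, or the limit has at least two nonconstant components, all of which are disks.
\end{lemma}

\begin{proof}
By $(*)$ we may assume that there is just one nonconstant component. Suppose it is a bubble. Then $u_\nu$ converges to a constant in $L$, locally uniformly away from one point of $D$. This is impossible, because $u_\nu(0)$ and $u_\nu(t_\nu)$ stay away from $L$ and $t\neq0$. So it is the principal component, and the convergence is smooth. Finally, $t<1$ because $D_0\cap L=\emptyset$.
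\end{proof}

\begin{lemma}\label{lem:odd}
If $t_0$ is a sufficiently small regular value of $t:\MM\to(0,1)$, then $\MM(t_0,J^1)$ is a finite set of odd cardinality.
\end{lemma}

\begin{proof}
Join $J^0$ to $J^1$ by a path $(J^\tau)_{\tau\in[0,1]}$. We claim that $u(\p D)\subset O$ for all $u\in\MM(t,J)$, provided that $t$ is small and $J$ is close to this path. Indeed, suppose $t_\nu\to0$ and $J_\nu\to J^\tau$. Since $D_0$ and $D_\infty$ have positive distance, a nonconstant sphere bubbles off at $0$. By $(*)$ all other components are constant, so $u_\nu|_{\p D}$ converges uniformly to $y$. This proves the claim.

Next we compute $\MM(t,J^0)$ for small $t$. The $S^2$-component $\varphi$ of an element is meromorphic and real on $\p D$. It has a single simple pole, at $0$, and it vanishes at $1$. By reflection,
$$
   \varphi(z)=\beta/z+\bar\beta z-2\,{\rm Re}\,\beta
$$
for some $\beta\in\C$. The condition $\varphi(t)=z_0$ reads
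$$
   (t^{-1}+t-2)\,{\rm Re}\,\beta+i\,(t^{-1}-t)\,{\rm Im}\,\beta=z_0.
$$
It has a unique solution $\beta\neq0$, which tends to $0$ with $t$. The map $\varphi$ has area $A$. So the $V$-component has area zero and is constant equal to $y_V$. Hence $\MM(t,J^0)$ consists of exactly one point.

This point is regular. The linearized problem splits into two problems of index zero. In the $V$-direction the solutions are constant, so they vanish by the constraint at $1$. In the $S^2$-direction they are holomorphic sections of a line bundle pair of Maslov index $4$ with two interior zeros and a boundary zero. As $2\cdot2+1>4$, they vanish too.

Now fix a small regular value $t_0$. Perturb the path $J^\tau$ slightly, with fixed ends, so that $\bigcup_\tau\{\tau\}\times\MM(t_0,J^\tau)$ becomes a $1$-dimensional cobordism. All disks in it have boundary in $O$. By $(*)$ and Lemma~\ref{lem:two} the cobordism is compact, and the lemma follows.
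\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for fibre bundles]
By Lemma~\ref{lem:odd}, the $1$-manifold $\MM\cap\{t\geq t_0\}$ has an odd number of boundary points. So it contains a sequence $(t_\nu,u_\nu)$ with no convergent subsequence. By Lemma~\ref{lem:two}, its Gromov limit contains at least two nonconstant disks. One of them, say $w$, has intersection number zero with $D_\infty$, and is therefore disjoint from it. Thus $w$ is a disk in $V\times B^2(r)$ with area in $(0,A)$.

Each loop $f\circ u_\nu|_{\p D}$ passes through $f(y)=x$. By Theorem~\ref{thm:conf} it lies in $B_\rho(x)$. Hence $f\circ w|_{\p D}$ lies in the closure of this ball, so it is contractible.
\end{proof}

\section{Proofs in the general case}

To pass from fibre bundles to maps of finite type, we multiply $L$ by a suitable closed manifold $Q$. This costs nothing symplectically, because we can place $Q$ in its own cotangent bundle.
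\medskip

{\bf Stable fibering. }
We use the closed fibre smoothing theorem from~\cite{CG}.

\begin{thm}[Casson--Gottlieb]\label{thm:CG}
Let $Y\to N$ be a fibration over a closed manifold whose fibre has the homotopy type of a finite complex. Then, for some $d$, the fibration $Y\times T^d\to N$ is fibre homotopy equivalent to a smooth fibre bundle whose fibre is a compact manifold, possibly with boundary.
\end{thm}

The next lemma combines this theorem with the familiar argument for stable uniqueness of thickenings, which goes back to Mazur~\cite{Maz}.

\begin{lemma}\label{lem:fibering}
Let $f:L\to N$ be a map of finite type between closed manifolds. Then there is a closed connected manifold $Q=T^d\times S^m$ such that $f\circ\pr:L\times Q\to N$ is homotopic to a smooth fibre bundle.
\end{lemma}

\begin{proof}
The homotopy fibre has finitely many components. Lifting $f$ to a finite cover of $N$, we may assume that it is connected. The product of a finitely dominated complex with a circle has the homotopy type of a finite complex~\cite{Mat}. So Theorem~\ref{thm:CG} gives a smooth bundle $b:Y\to N$ with compact total space, and a homotopy equivalence
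$$
   h:L_1:=L\times T^d\to Y\qquad\text{with}\quad b\circ h\simeq f\circ\pr.
$$
After multiplying both sides by one more circle, $h$ is a simple homotopy equivalence, by the product formula for Whitehead torsion (see~\cite{Co}).

Choose a Euclidean vector bundle $\nu$ over $Y$ of rank at least $3$ such that $h^*(TY\oplus\nu)\cong TL_1\oplus\R^{m+1}$ with $m\geq\dim L_1+5$. Let $\chi:Y\to[0,1]$ be a smooth function with $\chi^{-1}(1)=\p Y$ and $d\chi\neq0$ along $\p Y$. Set
$$
   Y':=\{(y,e)\in\nu\mid\chi(y)+|e|^2\leq1\}.
$$
This is the disk bundle of $\nu$ with rounded corners. The projection $\p Y'\to N$ is a submersion, hence a fibre bundle. Since $\nu$ has rank at least $3$, the inclusion $\p Y'\subset Y'$ induces an isomorphism on $\pi_1$.

By general position, $h$ is homotopic to an embedding of $L_1$ into the interior of $Y'$. Its normal bundle is stably trivial of rank $m+1>\dim L_1$, hence trivial. Let $M$ be the complement in $Y'$ of an open tubular neighbourhood. It is a cobordism from $L_1\times S^m$ to $\p Y'$, and all three spaces have the fundamental group of $Y'$.

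By excision in the universal covers, the inclusion $L_1\times S^m\subset M$ is a homotopy equivalence with the same torsion as $h$, namely zero. By duality, the inclusion $\p Y'\subset M$ is also a homotopy equivalence. The $s$-cobordism theorem shows that $M$ is a product. The resulting diffeomorphism $L_1\times S^m\to\p Y'$, followed by the projection to $N$, is the required fibre bundle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Q$ be as in Lemma~\ref{lem:fibering}, viewed as the zero section of $T^*Q$. Apply Section~\ref{sec:bundles} to the Lagrangian submanifold
$$
   L\times Q\subset(V\times T^*Q)\times B^2(r).
$$
We obtain a disk of area in $(0,\pi r^2)$ which is vertical for $f\circ\pr$. Its $T^*Q$-component has area zero by Stokes' theorem. So its projection to $V\times B^2(r)$ is the required disk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:proj}]
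We use the standard lift along the Hopf fibration; compare the treatment of exact Lagrangians in~\cite{Zi,CM}. After a unitary transformation, $L$ misses the point $[0:\dots:0:1]$. Its preimage $\hat L\subset S^{2n+1}$ is then a closed Lagrangian submanifold of $\C^n\times B^2(1)$.

The homotopy fibre of $\hat L\to L\to N$ is a circle bundle over that of $f$. It is dominated by the pullback of this bundle to a dominating finite complex, so the map is of finite type. Theorem~\ref{thm:main} gives a vertical disk on $\hat L$ with area in $(0,\pi)$. Replace it by a disk in $S^{2n+1}$ with the same boundary, and project to $\CP^n$. Neither step changes the area. If the area exceeds $\pi/2$, reverse the orientation and take the connected sum with a line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disp}]
We use the figure eight trick of Gromov and Polterovich~\cite{Gr,Po}. Suppose that $\phi_1(L)\cap L=\emptyset$, where $\phi_t$ is generated by a Hamiltonian $H_t$ which vanishes for $t$ near $0$ and $1$. Let $S^1=[-1,1]/(-1\sim1)$. The loop $\psi_t:=\phi_{|t|}$ is generated by $G_t:={\rm sign}(t)H_{|t|}$. Its Lagrangian suspension is
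$$
   L\times S^1\to V\times T^*S^1,\qquad
   (y,t)\mapsto\bigl(\psi_t(y),t,-G_t(\psi_t(y))\bigr).
$$
The projection of its image to $T^*S^1$ lies in the union of the zero section and two disjoint rectangles which avoid $t=0$ and $t=1$.

Immerse a thin neighbourhood of this union symplectically into $\C$, so that the zero section becomes a figure eight of signed area zero. We can arrange that the only overlap is between small neighbourhoods of the points $t=0$ and $t=1$ on the zero section. Over these neighbourhoods the suspension has the disjoint slices $L$ and $\phi_1(L)$. So we obtain a Lagrangian embedding of $L\times S^1$ into $V\times\C$. By Theorem~\ref{thm:main}, it bounds a disk $w$ of positive area which is vertical for $f\circ\pr$.

Each loop $\{y\}\times S^1$ bounds a vertical disk of area zero. Indeed, its $V$-component retraces a path, and its $\C$-component encloses the signed area $\pm\int G_t(\psi_t(y))\,dt=0$. Adding a multiple of this disk to $w$, we may assume that the boundary of $w$ lies in $L\times\{0\}$. The projection of $w$ to $V$ is then a vertical disk on $L$ of positive area, contrary to the hypothesis.
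\end{proof}

\begin{thebibliography}{99}

\bibitem{ALP} M.~Audin, F.~Lalonde and L.~Polterovich, {\em Symplectic rigidity: Lagrangian submanifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser (1994).

\bibitem{CG} A.~Casson and D.~Gottlieb, {\em Fibrations with compact fibres}, Amer. J. Math. 99 (1977), 159--189.

\bibitem{CM} K.~Cieliebak and K.~Mohnke, {\em Punctured holomorphic curves and Lagrangian embeddings}, Invent. Math. 212 (2018), 213--295; arXiv:1411.1870.

\bibitem{Co} M.~Cohen, {\em A course in simple-homotopy theory}, Springer (1973).

\bibitem{Da1} M.~Damian, {\em Floer homology on the universal cover, Audin's conjecture and other constraints on Lagrangian submanifolds}, Comment. Math. Helv. 87 (2012); arXiv:1006.3398.

\bibitem{Da2} M.~Damian, {\em On the topology of monotone Lagrangian submanifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015); arXiv:1206.2676.

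\bibitem{EGH} Y.~Eliashberg, A.~Givental and H.~Hofer, {\em Introduction to symplectic field theory}, Geom. Funct. Anal., Special Volume, Part II (2000), 560--673.

\bibitem{Fi} J.~Fish, {\em Target-local Gromov compactness}, Geom. Topol. 15 (2011), 765--826.

\bibitem{FH} J.~Fish and H.~Hofer, {\em Exhaustive Gromov compactness for pseudoholomorphic curves}, Ast\'erisque 415 (2020); arXiv:1811.09321.

\bibitem{Fr} U.~Frauenfelder, {\em Gromov convergence of pseudoholomorphic disks}, J. Fixed Point Theory Appl. 3 (2008), 215--271.

\bibitem{Fu} K.~Fukaya, {\em Application of Floer homology of Lagrangian submanifolds to symplectic topology}, in: Morse theoretic methods in nonlinear analysis and in symplectic topology, Springer (2006).

\bibitem{Gr} M.~Gromov, {\em Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{Ir} K.~Irie, {\em Chain level loop bracket and pseudo-holomorphic disks}, J. Topol. 13 (2020), 870--938.

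\bibitem{Li} S.~Li, {\em Floer theory on based loops and fundamental groups of Lagrangians in $\C^n$}, arXiv:2611.06574.

\bibitem{Mat} M.~Mather, {\em Counting homotopy types of manifolds}, Topology 4 (1965), 93--94.

\bibitem{Maz} B.~Mazur, {\em Stable equivalence of differentiable manifolds}, Bull. Amer. Math. Soc. 67 (1961), 377--384.

\bibitem{MS} D.~McDuff and D.~Salamon, {\em $J$-holomorphic curves and symplectic topology}, 2nd edition, Amer. Math. Soc. (2012).

\bibitem{MO} C.~Membrez and E.~Opshtein, {\em $C^0$-rigidity of Lagrangian submanifolds and punctured holomorphic disks in the cotangent bundle}, Compos. Math. 157 (2021); arXiv:1712.06404.

\bibitem{Po} L.~Polterovich, {\em The geometry of the group of symplectic diffeomorphisms}, Birkh\"auser (2001).

\bibitem{Si2} J.-C.~Sikorav, {\em Quelques propri\'et\'es des plongements lagrangiens}, M\'em. Soc. Math. France 46 (1991), 151--167.

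\bibitem{Si} J.-C.~Sikorav, {\em Some properties of holomorphic curves in almost complex manifolds}, in: Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser (1994).

\bibitem{Vi} C.~Viterbo, {\em Symplectic real algebraic geometry}, preprint.

\bibitem{We} C.~Wendl, {\em Lectures on symplectic field theory}, arXiv:1612.01009.

\bibitem{Zi} F.~Ziltener, {\em On the strict Arnold chord property and coisotropic submanifolds of complex projective space}, Int. Math. Res. Not. (2016).

\end{thebibliography}
\end{document}
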